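\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem*{quoted}{Theorem}
\theoremstyle{definition}\newtheorem{defn}{Definition}[section]

\newcommand{\C}{\mathrm{C}^*}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal M}

\begin{document}

\title[Finite stable rank and finite generation]{Simple exact C*-algebras of finite stable rank are finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple separable unital exact C*-algebra of stable rank $s$ is generated by a generic $(s+1)$-tuple of self-adjoint elements, and that $s+1$ is optimal for every $s$. In particular, such an algebra is singly generated if it has stable rank one. Exactness is needed only to ensure that quasitraces are traces.
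\end{abstract}
\maketitle

\section{Introduction}

How many elements does it take to generate a simple separable unital C*-algebra? One is enough if the algebra is $\mathcal Z$-stable \cite{TW}, and Li, Niu and Ruzicka \cite{LNR} proved the same for simple AH algebras with diagonal maps, among them the Villadsen algebras of the first type. Elliott, Li and Niu \cite{ELN1} then found Villadsen algebras of the second type which are not singly generated, and they asked whether stable rank one forces single generation. Since then, a solution of the generator problem for $\mathrm{II}_1$ factors has appeared \cite{OAI}, and single generation has been proved for a class of crossed products \cite{ELN3} and under comparison hypotheses (\cite{BCC}, \cite{ELN2}, \cite{Ma}). In particular, \cite{ELN2} covers every simple separable unital algebra which has a trace and strict comparison by traces. Villadsen's examples, however, fail strict comparison.

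Our main theorem (Theorem \ref{T:main}) bounds the number of generators by the stable rank, with no assumption of comparison, divisibility, or inductive limit structure. It says that if $A$ is simple, separable and unital, its quasitraces are traces, and $\sr(A)\le s$, then a generic $(s+1)$-tuple of self-adjoint elements generates $A$. For the generator rank of Thiel \cite{Th}, this means
\[
\rr(A)\le\gr(A)\le\sr(A),
\]
where the first inequality is Thiel's. The hypothesis on quasitraces holds for all exact algebras \cite{H}, so the case $s=1$ answers the question above for unital exact algebras. The cases $s>1$ show that the counterexamples of \cite{ELN1}, and Villadsen's algebras of higher finite stable rank \cite{V}, are finitely generated. For no $s$ can the number $s+1$ be lowered (Theorem \ref{T:sharp}).

To prove the theorem, we perturb a tuple so that the algebra it generates almost contains a given element. The perturbation stores finitely many small elements, and three facts make these suffice:
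\begin{enumerate}
\item a finite subset of a small corner can be approximated, uniformly in trace, using four self-adjoint elements;
\item once a few more elements are stored, what remains of the error has bounded rank in every irreducible representation;
\item an operator of bounded rank can be recovered from a few small elements, because a generic $(s+1)$-tuple has no algebraic vector (Definition \ref{D:alg}).
\end{enumerate}
The plan of generating a corner tracially and then storing the errors is taken from \cite{ELN2}, where both steps depend on strict comparison. For (1) we quote from the preprint \cite{OAI} that the free group factors are singly generated. The exact value of $s$ matters only in (3).

Section \ref{S:prelim} fixes the terminology. Section \ref{S:main} contains the lemmas, followed by the theorems and their corollaries.

\section{Definitions}\label{S:prelim}

Until Section \ref{S:results}, $A$ is a simple, separable, unital, infinite-dimensional C*-algebra with $\sr(A)\le s<\infty$, all of whose $2$-quasitraces are traces. A \emph{tuple} is an element $a=(a_0,\dots,a_s)$ of $A_\sa^{s+1}$. A property is \emph{generic} if it holds on a dense $G_\delta$ set. For positive $h$, we write $[h]$ for its Cuntz class, $\her(h)=\overline{hAh}$, and $d_\tau(h)=\lim_n\tau(h^{1/n})$. Representations are omitted from the notation.

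Since $A$ is stably finite \cite{Ri}, its tracial state space $T(A)$ is nonempty \cite{BH}. Every $\pi_\tau(A)''$ is of type $\mathrm{II}_1$, and no nonzero element of $A$ is compact in an irreducible representation. We also use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Given nonzero hereditary subalgebras $H,J_1,\dots,J_n$, there are a nonzero $h\in H_+$ and $t_i\in A$ with $t_i^*t_i=h$ and $t_it_i^*\in J_i$.
\item\label{F2} Given a nonzero $h\in A_+$, an integer $n$, and finitely many vectors in an irreducible representation, some positive contraction $c$ with $n[c]\le[h]$ fixes these vectors. This follows from Glimm's halving lemma and Kadison's transitivity theorem.
\item\label{F3} If $x,y$ are positive matrices over $A$ with $d_\tau(x)<d_\tau(y)$ for all $\tau\in T(A)$, and $\eps>0$, then $k[(x-\eps)_+]\le k[y]$ for some $k\ge1$ (\cite{BH}, \cite[Sections 3 and 4]{Ro}). This uses the hypothesis on quasitraces.
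\item\label{F4} The left invertible matrices are dense in $\M_{(n+s-1)\times n}(A)$. For $n=1$ this is the definition of $\sr(A)\le s$, and the general case follows by Gaussian elimination (cf.\ \cite[Section 6]{Ri}).
\item\label{F5} A separable representation $\pi$ of $A$ is a direct integral of irreducible ones, and the elements of $\pi(A)''$ are decomposable. Spectral projections, range projections and infima are computed fibrewise. If $q\in\pi(A)''$ is a projection of bounded rank in the fibres, then $q\pi(A)''q$ satisfies a polynomial identity and so is of type I.
\end{enumerate}

\begin{defn}\label{D:alg}
A nonzero vector $\eta$ in a representation of $A$ is \emph{algebraic} for a tuple $a$, of \emph{degree} at most $D$, if $\operatorname{span}\{a_l^k\eta\mid k\ge0\}$ has dimension at most $D$ for each $l$. A tuple is \emph{transcendental} if it has no algebraic vector of any degree in any representation.
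\end{defn}

\begin{defn}
An element of $A_\sa$ is \emph{diffuse} if its spectral measure has no atoms for any $\tau\in T(A)$. A positive element $e$ of norm one is \emph{regular} if these measures have no atoms in $(0,1]$ and $\tau\mapsto d_\tau(e)$ is continuous.
\end{defn}

\begin{defn}\label{D:marked}
A tuple $a$ is \emph{marked} by orthogonal regular elements $e_0,e_1$ if
\begin{enumerate}
\item $(s+2)([e_0]+[e_1])\le[1]$,
\item $a_l\le e_l$ and $a_le_l=e_l^2$ for $l=0,1$.
\end{enumerate}
In this case put $\kappa_l=\min(1,4e_l/3)$, and let $F_l\in A^{**}$ be the spectral projection of $e_l$ for $[3/4,1]$, which is the kernel projection of $1-\kappa_l$. The \emph{associated space} is the Baire space
\[
\Omega=\{b\in A_\sa^{s+1}\mid \|b_l-a_l\|<1/8\text{ for all }l,\ (b_l-a_l)F_l=0\text{ for }l=0,1\}.
\]
\end{defn}

Two elementary observations follow.

\begin{lemm}\label{L:open}
The tuples with no algebraic vector of degree at most $D$ form an open set. A tuple with an algebraic vector has one in an irreducible representation.
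\end{lemm}

\begin{proof}
A vector of degree at most $D$ exists exactly when $\sum_lP_l(a_l)^2$ is not invertible for some monic polynomials $P_l$ of degree $D$ with roots in $[-\|a_l\|,\|a_l\|]$. Compactness of the set of roots gives the first claim. The second holds because a noninvertible positive element is annihilated by a pure state.
\end{proof}

\begin{lemm}\label{L:Omega}
Let $b\in\Omega$ and $l\in\{0,1\}$. Then $b_lF_l=e_lF_l$ and $[(b_l-1/2)_+]\le[e_l]$. If $f$ is continuous and vanishes on $(-\infty,7/8]$, then $f(b_l)=f(e_l)$. No nonzero vector lies in the spectral subspaces of both $b_0$ and $b_1$ for $[3/4,\infty)$.
\end{lemm}

\begin{proof}
The first identity is immediate, and the rest follows from $b_l\le e_l+1/8$. Indeed, this gives the Cuntz inequality, and it gives $b_l\le7/8$ on the range of $1-F_l$. A common unit vector would satisfy $\langle(e_0+e_1)\eta,\eta\rangle\ge5/4$.
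\end{proof}

\section{Generators for an Algebra of Finite Stable Rank}\label{S:main}

\subsection{Preliminary Lemmas}

The stable rank enters through the next lemma, which finds an approximate cokernel for a matrix with $s$ more rows than columns.

\begin{lem}\label{L:coker}
Let $L\in\M_{(N+s)\times N}(A)$ and $W_1,\dots,W_k\in\M_{(N+s)\times1}(A)$, and let $c\in A$ be a positive contraction with $[c]+\sum_j[W_j^*W_j]\le[1]$. For every $\eps>0$ there is a column $\theta$ with $\|\theta\|\le1$ such that $\theta^*L$, $\theta^*W_j$ and $\theta^*\theta c-c$ all have norm less than $\eps$.
\end{lem}

\begin{proof}
Fix $\delta>0$. The Cuntz inequality gives $x_0,\dots,x_k\in A$ with $x_i^*x_j=0$ for $i\ne j$, $x_0^*x_0=(c-\delta)_+$, and $x_j^*x_j=(W_j^*W_j-\delta)_+$ for $j\ge1$. Put $W=\sum_{j\ge1}W_jx_j^*$. Since $Wx_j=W_j(W_j^*W_j-\delta)_+$, there is $y_j\in x_jA$ with $\|Wy_j-W_j\|\le2\sqrt\delta$.

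By \ref{F4}, choose a left invertible matrix $(L'\ W')$ with $\|L'-L\|<\delta$ and $\|(W'-W)y_j\|<\delta$. Let $r$ be the last row of a left inverse, and put $\sigma=x_0^*r$. Then $\sigma L'=0$ and $\sigma W'y_j=x_0^*y_j=0$. As $rr^*$ is invertible, $\sigma\sigma^*$ dominates a positive multiple of $(c-\delta)_+$. Thus $\theta=\sigma^*(\sigma\sigma^*+t)^{-1/2}$ works when $\delta$, and then $t>0$, are small.
\end{proof}

\begin{lem}\label{L:trans}
Let $h\in A_+$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $\rho[h]\ge(N+s)[1]$, and let $c_i,w_i\in\M_{1\times N}(A)$ for $1\le i\le\rho$. For generic $Z\in A$, if $H$ is an irreducible representation and $\zeta\in H^N$ satisfies $(c_i+hZw_i)\zeta=0$ for all $i$, then $w_1\zeta,\dots,w_\rho\zeta$ are linearly dependent.
\item Suppose $\rho[h]\ge s[1]$. For generic $(a,Z)\in A_\sa\times A$, the space $\ker a\cap\ker hZ$ has dimension less than $\rho$ in every irreducible representation.
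\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $V\in\M_{(N+s)\times\rho}(A)$ with $V(h\otimes1_\rho)V^*=1$, and put $\gamma=(4\|V\|^2\|h\|)^{-1}$. Suppose $\|\zeta\|=1$ and the $w_i\zeta$ are independent. By transitivity there are $n\in\mathbb N$ and elements $r_i$ of a fixed countable dense subset of $A$ such that
\begin{equation}\label{E:cone}
\|w_1\zeta\|\ge1/n,\qquad\sum_{i,j}\|(r_iw_j-\delta_{ij}w_1)\zeta\|\le\gamma\|w_1\zeta\|.
\end{equation}
Fix $n$ and the $r_i$. Consider the set of those $Z$ for which no unit vector in any representation satisfies both \eqref{E:cone} and the equations. It is open, by compactness of the state space of $\M_N(A)$, so it suffices to prove that it is dense.

Given $Z$, put $L=V(c_i+hZw_i)_i$. Take $\theta$ from Lemma \ref{L:coker} with $c=1$ and tolerance $\eps^2$. Replace $Z$ by $Z+\eps\sum_i(V^*\theta)_ir_i$, and let $L'$ be the new matrix. If $\zeta$ satisfies \eqref{E:cone}, then
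\[
\|L'\zeta-L\zeta-\eps\theta w_1\zeta\|\le\eps\|w_1\zeta\|/4.
\]
Hence $\theta^*L'\zeta\ne0$ when $\eps$ is small.

(b) Use the same argument with $N=\rho$, with the coordinate rows as the $w_i$, and with $V\in\M_{s\times\rho}(A)$. Now $L$ consists of $a\otimes1_\rho$ placed above $V(hZ\otimes1_\rho)$. Using \ref{F2}, add to the countable data a positive contraction $c$ with $(\rho+1)[c]\le[1]$, and add $(1+\sum_i\|r_i\|)\sum_j\|(1-c)w_j\zeta\|$ to the sum in \eqref{E:cone}. In Lemma \ref{L:coker}, let $W_j$ have the single entry $c$ in row $j\le\rho$, and write $\theta=(\theta_1,\dots,\theta_\rho,\theta')$. Add $\eps\sum_i(V^*\theta')_ir_i$ to $Z$, and add $\eps\sum_i(\theta_ir_i+r_i^*\theta_i^*)$ to $a$. The new terms are controlled by
\[
\|r_i^*\theta_i^*w_j\zeta\|\le\|r_i\|\big(\eps^2+\|(1-c)w_j\zeta\|\big).
\]
So again $\theta^*L'\zeta\neq0$ for small $\eps$, provided $\gamma$ is small in terms of $V$ and $h$.
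\end{proof}

\begin{lem}\label{L:thin}
Let $g,g',h\in A_+$ satisfy $g'g=g$ and $\sup_\tau d_\tau(g')<\inf_\tau d_\tau(h)$. There is an integer $\rho$ with the following property. For any $c,d\in A$ and generic $Z\in A$, the space
\[
d\big(\overline{gH}\cap\ker(c+hZd)\big)
\]
has dimension less than $\rho$ in every irreducible representation $H$.
\end{lem}

\begin{proof}
Choose fractions $m/n<(m+1)/n$ strictly between the supremum and the infimum. Applying \ref{F3} twice and passing to a large common multiple, we get $\rho,N$ with $\rho[(g'-1/4)_+]\le N[1]$ and $(N+s)[1]\le\rho[h]$. So there are $w_1,\dots,w_\rho\in\M_{1\times N}(A)$ with $w_iw_j^*=\delta_{ij}(2g'-1)_+$. For $\xi_1,\dots,\xi_\rho\in\overline{gH}$, the vector $\zeta=\sum_iw_i^*\xi_i$ satisfies $w_i\zeta=\xi_i$. Apply Lemma \ref{L:trans}(a) to the rows $cw_i$ and $dw_i$.
\end{proof}

Put $\|x\|_2=\sup_\tau\tau(x^*x)^{1/2}$ and fix a free ultrafilter $\omega$. Let $\MM$ be the quotient of $\ell^\infty(A)$ by the sequences with $\lim_\omega\|x_n\|_2=0$. A \emph{limit trace} on $\MM$ is one of the form $\lim_\omega\tau_n(x_n)$. Suppose $D\subseteq A$ is hereditary, with support projection $p\in A^{**}$, and $\tau\mapsto\tau(p)$ is continuous. By Dini's theorem, an increasing approximate unit of $D$ converges to $p$ in $\|\cdot\|_2$. We may then regard $p$ as an element of $\MM$, and elements of $p\MM p$ lift to sequences in $D$.

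In stable rank one, the first assertion of the next lemma is due to Fu \cite{Fu}. The second uses the following part of \cite[Proposition 5.7]{PR}.

\begin{quoted}[Perera and R\o rdam]
Let $f$ be a projection in a separable C*-algebra $B$ of real rank zero. If $fBf$ has no nonzero representation of dimension less than $n$, then it has a unital finite-dimensional subalgebra whose simple summands all have size at least $n$.
\end{quoted}

\begin{lem}\label{L:signs}
The algebra $\MM$ has real rank zero. For every projection $f\in\MM$ and finite set $G\subseteq\MM$, there is a self-adjoint $d$ with $d^2=f$ such that $\tau(dg)=0$ for all $g\in G$ and all limit traces $\tau$.
\end{lem}

\begin{proof}
Given $\eta>0$, choose $h\neq0$ with $\sup_\tau d_\tau(h)<\eta$. Let $(a,Z)$ be as in Lemma \ref{L:trans}(b), and let $q$ be the projection onto $\ker a\cap\ker hZ$. By \ref{F5}, $q$ vanishes in every $\pi_\tau(A)''$. So the kernel projection of $a$ is subequivalent there to the support of $h$. By compactness of $T(A)$, there is $\delta>0$ such that all spectral measures of $a$ give $[-\delta,\delta]$ mass less than $\eta$. Then those of $a+\eps\max(-1,\min(1,a/\delta))$ give $(-\eps,\eps)$ mass less than $\eta$. Such $a$ are dense. Working along a sequence with $\eta\to0$, we see that each self-adjoint element of $\MM$ is within $2\eps$ of an invertible self-adjoint element.

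For the second assertion, a diagonal argument shows that it suffices to find a self-adjoint contraction $d\in f\MM f$ with $\|d^2-f\|_2$ and all $|\tau(dg)|$ arbitrarily small. By real rank zero, $f$ is a finite sum of projections, each of which compresses every $g\in G$ almost to a scalar. Treating these projections separately, we may assume $G=\{1\}$.

Choose $c\in A_+$ of norm one with $\sup_\tau d_\tau(c)<\eta$. Choose a projection $f'$ in the hereditary subalgebra of $\MM$ generated by $f+c$ which acts as a unit on $f$ and $c$ to within $\eta$. Then $\tau(f')\le\tau(f)+\eta$, so $\|f'-f\|_2^2\le3\eta$. Let $B$ be a separable subalgebra of real rank zero containing $A$ and $f'$. For small $\eta$ we have $(c-1/2)_+\precsim f'$ in $B$. Thus $f'$ is full, and $f'Bf'$, like $B$, has no finite-dimensional representation. The theorem above yields a symmetry $d'$ of $f'Bf'$ with $|\tau(d')|\le\eta$ for all $\tau$. Take $d=fd'f$.
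\end{proof}

\begin{lem}\label{L:diffuse}
Let $D\subseteq A$ be hereditary, with support projection $p$, and suppose $\tau\mapsto\tau(p)$ is continuous. Let $a\in A_\sa$ commute with $p$, and suppose that its restriction to $1-p$ has atomless spectral measures. Then $a+y$ is diffuse for generic $y\in D_\sa$. Moreover, every nonzero hereditary subalgebra of $A$ contains a regular element.
\end{lem}

\begin{proof}
By compactness, the set of $y$ for which all atoms have mass less than $\eta$ is open. By Lemma \ref{L:signs}, every projection of $\MM$ is a sum of two projections with equal limit traces. So there is an arbitrarily small self-adjoint $y\in p\MM p$ such that $p(a+y)$ has finite spectrum in $p\MM p$, with eigenprojections of trace less than $\eta/2$. Lift $y$ to a sequence $(y_n)$ in $D_\sa$ of the same norm. For $\omega$-almost all $n$, every atom of $a+y_n$ has mass less than $\eta$; otherwise $a+y$ would have an atom of mass at least $\eta$ for a limit trace. The same argument applies at every point of $a+D_\sa$, so the open set is dense.

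For the last claim, take $c\geq0$ of norm one in the given subalgebra, and a diffuse $y$ with $\|y-c\|<1/4$. Then $(y-1/2)_+=t^*t$ for some $t$ with $tt^*\in\her(c)$, and a multiple of $tt^*$ is regular.
\end{proof}

In the next two lemmas, $e$ is regular, $p$ is its support projection, $E=\her(e)$, and $N=E+\mathbb Cp$. Traces are normalized so that $\tau(p)=1$; they then form a compact convex set of states of $N$. Put $m(g)=\sup_\tau|\tau(g)|$. We shall make unitaries almost free for all traces at once. The construction combines ideas from Popa's incremental patching \cite{Po} and from free unitary Brownian motion \cite{Bi}.

\begin{lem}\label{L:noise}
Let $G$ be a finite set of unitaries of $N$ containing $p$, and let $\eps>0$. There is $X\in E_\sa$ such that, for all $\tau$ and all $g,g'\in G$,
\begin{gather*}
\tau(X^4)\le40,\qquad|\tau(Xg)|\le\eps,\qquad|\tau(X^2g)-\tau(g)|\le\eps,\\
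|\tau(XgXg')|\le m(g)+m(g')+\eps.
\end{gather*}
\end{lem}

\begin{proof}
There are unitaries $u_1,\dots,u_r\in N$ such that $\Phi(g)=r^{-1}\sum_iu_igu_i^*$ satisfies
\[
\tau(|\Phi(g)|^2)\le(m(g)+\eps)^2\quad\text{for all }\tau\text{ and }g\in G.
\]
For finitely many traces this follows from the theorems of Dixmier and Kaplansky, since the centre-valued trace of $g$ has norm at most $m(g)$. The left side is convex in $\Phi$ and continuous and affine in $\tau$, so the minimax theorem gives the general case. Doubling the list, we assume that it consists of pairs $u,\sqrt{-1}\,u$.

It suffices to find $X$ in $p\MM p$, with $\tau(X^4)\le38$ and errors $O(\eps)$. By real rank zero, write $p=\sum_jf_j$ as a sum of projections, with states $\lambda_j$, so that $\|f_jxf_j-\lambda_j(x)f_j\|\le\eps$ for all $x$ of the form $g$, $u_ig$, $gu_i^*$ or $u_igu_i^*$. Use Lemma \ref{L:signs} to choose, in lexicographic order, self-adjoint $d_{ij}$ with $d_{ij}^2=f_j$. We require that $\tau(d_{ij}w)=0$ for every product $w$ of at most eight factors taken from $G$, the $u_k^{\pm1}$, and the earlier $d$'s. Put
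\[
X_i=(2r)^{-1/2}\sum_j(d_{ij}u_i+u_i^*d_{ij}),\qquad S_i=X_1+\dots+X_i,\qquad X=S_r.
\]
Then $\tau(Xg)=0$ and $\tau(S_{i-1}X_i)=\tau(S_{i-1}^3X_i)=0$. Since $\|X_i\|^2\le2/r\le1$, we get $\tau(S_i^2)\le2$ and $\tau(S_i^4)\le\tau(S_{i-1}^4)+38/r$.

In $\tau(XgXg')$, only the terms containing the same $d_{ij}$ twice survive. They have the form $\tau(d_{ij}xd_{ij}x')=\tau(f_j)(\lambda_j(x)\lambda_j(x')+O(\eps))$. The main terms containing $u_i$ twice, or $u_i^*$ twice, cancel between $u$ and $\sqrt{-1}\,u$. Hence
\[
\tau(XgXg')=\frac12\sum_j\tau(f_j)\big(\lambda_j(\Phi(g))\lambda_j(g')+\lambda_j(g)\lambda_j(\Phi(g'))\big)+O(\eps).
\]
For $g=p$ this is $\tau(g')+O(\eps)$. In general $\sum_j\tau(f_j)|\lambda_j(\Phi(g))|\le m(g)+2\eps$, which gives the last estimate.
\end{proof}

We need the next result, from \cite{OAI}, only for the free group factors.

\begin{quoted}[OpenAI]
Every $\mathrm{II}_1$ factor with separable predual is generated by two self-adjoint elements.
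\end{quoted}

\begin{lem}\label{L:tracial}
Given $x_1,\dots,x_K\in E_\sa$ and $\eta>0$, there are $y_1,\dots,y_4\in E_\sa$ and self-adjoint $x_k'\in\C(e,y_1,\dots,y_4)$ with $\|x_k-x_k'\|_2<\eta$ for all $k$.
\end{lem}

\begin{proof}
We may assume that $K\ge2$ and $x_k=\re U_k$ for unitaries $U_k\in N$. Given unitaries $v_1,\dots,v_K\in N$, consider the two families $v=(v_k)$ and $vU=(v_kU_k)$. Let $m_j$ be the maximum of $m(W)$ over the nonempty reduced words $W$ of length at most $j$, evaluated at either family. Put $m_0=0$. We claim that, for each $\ell$, the number $m_\ell$ can be made arbitrarily small.

Fix a small $\delta>0$, and let $k$ run repeatedly through $1,\dots,K$. At each step replace $v_k$ by $\exp(\sqrt{-1}\,\delta X)v_k$. Here $X$ comes from Lemma \ref{L:noise}, with $\eps=\delta^2$ and with $G$ the set of current words of length at most $\ell$ in either family. Let $W$ be cyclically reduced of length $j\le\ell$, with $n$ occurrences of the $k$th letter or its inverse. Expand its new trace to second order in $\delta$. By H\"older's inequality and the bound on $\tau(X^4)$, the remainder is $O(\delta^3)$. As $W$ is cyclically reduced, the $n$ exponentials are inserted at distinct places in the cyclic word. So each mixed term is $\pm\delta^2\tau(XgXg')$, with $g,g'$ nonempty reduced words shorter than $W$. The new trace is therefore
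\[
(1-n\delta^2/2)\tau(W)+O(\delta^2m_{j-1}+\delta^3),
\]
with constants depending only on $\ell$. We have $n\ge1$ at least once in every $K$ steps, and every reduced word is conjugate to a cyclically reduced one. So, along the iteration, $\limsup m_j=O(\limsup m_{j-1}+\delta)$, with constants depending only on $\ell$ and $K$. Thus $\limsup m_\ell=O(\delta)$, which proves the claim.

Let $g_1,\dots,g_K$ be the generators of the free group $\mathbb F_K$. By the theorem above and Kaplansky's density theorem, there are self-adjoint $Q_1,Q_2\in\mathbb C\mathbb F_K$, and elements $P_k$ of the unital algebra they generate, with $\|g_k-P_k\|_2<\eta/3$. Let $M$ bound the $\ell^1$-norms of the $P_k$. Choose $Q_3,Q_4$ and $P_k'$ in the same way, with $\|g_k-P_k'\|_2<\eta/(3M)$. These inequalities involve the traces of finitely many words. So we can choose $v$ such that they hold for both $v$ and $vU$, uniformly in $\tau$. Then $U_k=v_k^*(v_kU_k)$ is within $2\eta/3$ of $P_k(v)^*P_k'(vU)$.

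Obtain $y_1,\dots,y_4\in E_\sa$ from $Q_1(v),Q_2(v),Q_3(vU),Q_4(vU)$ by subtracting multiples of $p$. For large $n$, the elements $x_k'=e^{1/n}\re\big(P_k(v)^*P_k'(vU)\big)e^{1/n}$ are as required.
\end{proof}

The last preliminary lemma recovers operators of finite rank. Wronskians are used in a similar way in \cite{GK} to construct subspace designs. Put $p_k(t)=t^k$.

\begin{lem}\label{L:recover}
Let $a$ be transcendental, and let $u_0,\dots,u_L\in A$ satisfy $\sum_ku_k^*u_k=1$. Let $\Delta$ be an operator of rank less than $\rho$ on a representation space $H$ of $A$. Suppose that
\begin{equation}\label{E:R}
R_{l,d}(\Delta):=\sum_ku_k\,\Delta\,p_k^{(d)}(a_l)
\end{equation}
vanishes for $0\le l\le s$ and $0\le d<\rho$, where $p_k^{(d)}$ is the $d$th derivative. Then $\Delta=0$.
\end{lem}

\begin{proof}
Otherwise write $\Delta=\sum_{j=1}^n\langle\,\cdot\,,\eta_j\rangle\xi_j$, with $1\le n<\rho$ and both families independent. For $\zeta\in H$ put $f_{\zeta,j}(t)=\sum_k\langle\zeta,u_k\xi_j\rangle t^k$. Taking adjoints in \eqref{E:R} gives
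\begin{equation}\label{E:rel}
\sum_jf_{\zeta,j}^{(d)}(a_l)\eta_j=0\qquad(d<n).
\end{equation}
Let $V_i$ be the space of $c\in\mathbb C(t)^n$ such that $\sum_jc_jf_{\zeta,j}^{(d)}=0$ for all $\zeta$ and all $d\le i$. Since $\sum_k u_k^*u_k=1$, the space $V_0$ contains no nonzero constant vector.

If $V_{n-1}\ne0$, counting dimensions gives $V_i=V_{i+1}\ne0$ for some $i$. This space is closed under differentiation. A nonzero vector in it of minimal support, scaled to have a coordinate equal to $1$, is then constant, which is impossible.

Hence some $n$ of the relations \eqref{E:rel} have a coefficient matrix with nonzero determinant $P\in\mathbb C[t]$. By Cramer's rule $P(a_l)\eta_1=0$ for every $l$, so $\eta_1$ is algebraic. This is a contradiction.
\end{proof}

\subsection{Lemmas on Marked Tuples}

\begin{lem}\label{L:marked}
Given a tuple $x$ and $\eps>0$, there are a marked tuple $a$ and real numbers $\lambda_l$ with $\|x_l-(\lambda_l+\eps a_l)\|\le3\eps$ for all $l$.
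\end{lem}

\begin{proof}
For $l\ge2$ take $\lambda_l=0$ and $a_l=x_l/\eps$. For $l=0,1$ let $\lambda_l$ be the top of the spectrum of $x_l$, and put $d_l=\lambda_l-x_l$. In an irreducible representation choose orthonormal $\xi_0,\xi_1$ with $\|d_l\xi_l\|<\delta$. Choose orthogonal positive contractions $m_0,m_1\in A$ with $m_l\xi_l=\xi_l$. Put $c_l=f(m_l(1-d_l^2)m_l)$, where $0\le f\le1$ vanishes below $1-2\delta^2$ and equals $1$ above $1-\delta^2$.

Then $c_0c_1=0$, each $c_l$ is a unit for some nonzero hereditary subalgebra, and $\|d_lc_l\|\le2\delta(1+\|d_l\|)\le\eps$ for small $\delta$. By \ref{F1}, \ref{F2} and Lemma \ref{L:diffuse}, these subalgebras contain regular elements $e_0,e_1$ with $(s+2)([e_0]+[e_1])\le[1]$. Take $a_l=e_l-(1-c_l)d_l(1-c_l)/\eps$.
\end{proof}

For the rest of this subsection, fix a marked tuple and its associated space $\Omega$. The next lemma is the heart of the proof. An algebraic vector solves a linear system with $s$ more equations than unknowns, so Lemma \ref{L:coker} removes it when the eigenvalues are prescribed. The difficulty is to treat all nearby eigenvalues with a single perturbation. We use Fort's theorem \cite{Fo}: a map with closed graph from a Baire space to the closed subsets of a compact metric space is lower semicontinuous at generic points.

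\begin{lem}\label{L:transc}
A generic tuple in $\Omega$ is transcendental.
\end{lem}

\begin{proof}
Let $I=I_0\sqcup\dots\sqcup I_s$ be a finite set, and write $l(i)=l$ for $i\in I_l$. A \emph{solution} for $b\in\Omega$ consists of $\lambda\in\mathbb R^I$ and vectors $(\xi_i)_{i\in I}$ in some representation, such that $b_{l(i)}\xi_i=\lambda_i\xi_i$ and $\sum_{i\in I_l}\xi_i$ is independent of $l$. Restrict $\lambda$ to a large cube, and record a normalized solution by $\lambda$ and the vector state on $\M_{|I|}(A)$. The map from $b$ to its set of solutions has closed graph.

By Fort's theorem and Lemma \ref{L:diffuse}, a generic $a\in\Omega$ is a point of lower semicontinuity for every $I$ and has $a_0,a_1$ diffuse. Suppose that such an $a$ has an algebraic vector $\eta^0$. By Lemma \ref{L:open} we may take the representation to be irreducible. For each $l$, write $\eta^0=\sum_{i\in I_l}\xi_i^0$ as a sum of nonzero eigenvectors of $a_l$ with distinct eigenvalues $\lambda_i^0$. Put $N=|I|$.

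\emph{Step 1: the fixed data.} Call $i$ \emph{high} if $i\in I_0\cup I_1$ and $\lambda_i^0\ge3/4$. By Lemma \ref{L:Omega}, some $o\in I_0\cup I_1$ is not high. By symmetry assume $o\in I_1$, and scale so that $\|\xi_o^0\|=1$.

The spectrum of $e_0$ has no isolated point in $(0,1]$. So there are nonzero positive contractions $h=\psi(e_0)$ and $h'=\psi'(e_0)$, with $\psi'\psi=\psi$, such that the support of $\psi'$ lies in $(7/8,1)$ and misses $\{\lambda_i^0\mid i\in I_0\}$. Put $\kappa=\kappa_1+h'$. Then $(1-\kappa)\eta^0=(1-\kappa_1)\eta^0\ne0$, because $o$ is not high.

As $a_1$ is diffuse and $T(A)$ is compact, small neighbourhoods of $\Lambda=\{\lambda_i^0\mid i\in I_1\}$ have uniformly small spectral measure. Choose $g'=f'(a_1)$, where $0\le f'\le1$ equals $1$ near $\Lambda$, with $\sup_\tau d_\tau(g')<\inf_\tau d_\tau(h)$. Then $\tilde h=h(1-g')h\ne0$. Next choose $g=f(a_1)$, where $f\geq0$ equals $1$ near $\Lambda$ and $f'f=f$, with $f$ so narrow that Lemma \ref{L:thin} applies to $g$ and $\tilde h$. Let $\rho$ be the resulting integer.

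Choose $w>0$ so that the intervals $J_i=[\lambda_i^0-2w,\lambda_i^0+2w]$ have these properties:
\begin{itemize}
\item they are disjoint within each $I_l$;
\item for $i\in I_0\cup I_1$, $J_i$ lies above $1/2$ if $i$ is high, and below $3/4$ if not;
\item $\psi'=0$ on $J_i$ for $i\in I_0$, and $f=1$ on $J_i$ for $i\in I_1$.
\end{itemize}
Fix functions $0\le\chi_i\le1$, supported in $J_i$ and equal to $1$ on $[\lambda_i^0-w,\lambda_i^0+w]$. We also write $\chi_i$ for $\chi_i(a_{l(i)})$.

By transitivity, choose unitaries $v_i\in A$ such that $r_i=v_i/\|\xi_i^0\|$ sends $\xi_i^0$ to $\xi_o^0$. Choose $r\in A$ with $r(1-\kappa)\eta^0=\xi_o^0$. By \ref{F2}, choose a positive contraction $c$ which fixes $(1-\kappa)\eta^0$ and all the $\xi_i^0$, with $(2N+2s+5^N)[c]\le[e_0]$.

From now on, the constants in $O(\cdot)$ depend only on these data. Let $\gamma>0$ be small. By lower semicontinuity, every $b$ in some open neighbourhood $\mathcal U\subseteq\Omega$ of $a$ has a solution $(\lambda,\tilde\xi_i)$, with common sum $\eta$, such that $|\lambda_i-\lambda_i^0|<w/4$ and
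\begin{equation}\label{E:near}
\begin{gathered}
\|\tilde\xi_i\|-\|\xi_i^0\|,\qquad r_i\tilde\xi_i-\tilde\xi_o,\qquad r(1-\kappa)\eta-\tilde\xi_o,\\
(1-c)\tilde\xi_i,\qquad(1-c)(1-\kappa)\eta\qquad\text{are all }O(\gamma).
\end{gathered}
\end{equation}
We shall find $b\in\mathcal U$ with no such solution.

\emph{Step 2: a projection of bounded rank.} Let $W$ be the spectral projection of $a_1$ for $\bigcup_{i\in I_1}J_i$. Put $d=(1-\kappa_1)g$ and $T=(1-g')hZd$, with $Z$ small and generic. Then $T^2=0$ and $TF_1=F_1T=0$. Consider the unitary
\[
u=(1+T-T^*)(1+TT^*+T^*T)^{-1/2}.
\]
For $\xi$ in the range of $W$, the vector $\xi'=(1+T^*T)^{-1/2}\xi$ lies in the closed range of $g$, and $hu\xi=(h+\tilde hZd)\xi'$. If $d\xi'=0$, then $\xi=\xi'$ lies in the range of $F_1$, so $\chi_o\xi=0$. By Lemma \ref{L:thin}, in every irreducible representation the image under $\chi_o$ of $\{\xi=W\xi\mid hu\xi=0\}$ has dimension less than $\rho$.

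Replace $a_1$ by $ua_1u^*$, which keeps $a$ in $\mathcal U$, and let $W$ and the $\chi_i$ refer to the new tuple. Let $q=W\wedge\ker h$, which is the kernel projection of a positive element of $A$. Let $p\in A^{**}$ be the range projection of $\chi_oq$. Then $p$ has rank less than $\rho$ in every irreducible representation.

\emph{Step 3: cokernels on a grid.} Define $L(\lambda)\in\M_{(N+s)\times N}(A)$ by
\[
L(\lambda)(\xi_i)_i=\Big(\big((a_{l(i)}-\lambda_i)\xi_i\big)_{i\in I},\ \Big(\sum_{i\in I_l}\xi_i-\sum_{i\in I_0}\xi_i\Big)_{1\le l\le s}\Big).
\]
Let $\Gamma'$ be the diagonal matrix with $\chi_i$ in row $i$ and $1$ in the last $s$ rows. Let $\Gamma$ be the diagonal matrix with $\Gamma_i=0$ for high $i$, with $\Gamma_i=\chi_i(1-c)$ for the other $i$, and with $\Gamma_l=(1-\kappa)(1-c)$ in the last $s$ rows.

Let $\eps>0$ be small in terms of $\gamma$, and put $R=\eps/\sqrt\gamma$. Let $\mathcal Q$ be the set of $Q\in(R\mathbb Z)^I$ with $|Q-\lambda^0|\le w/2$, in the maximum norm. We choose columns $\theta_Q$ of norm at most one, successively for $Q\in\mathcal Q$, so that
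\begin{equation}\label{E:theta}
\begin{gathered}
\theta_Q^*L(Q),\qquad\theta_Q^*(\Gamma-\Gamma'),\qquad\theta_Q^*(c\otimes1),\qquad\theta_Q^*\theta_Q-c^2,\\
\theta_Q^*\theta_{Q'}\quad(0<|Q-Q'|\le2R)\qquad\text{are all }O(\eps^2).
\end{gathered}
\end{equation}
To do so, put $\theta_Q=\theta c$, with $\theta$ from Lemma \ref{L:coker}. As the $W_j$, take the columns of $\Gamma-\Gamma'$ and of $c\otimes1$, and the fewer than $5^N$ relevant $\theta_{Q'}$ already chosen. The lemma applies: by Lemma \ref{L:Omega} the high columns together contribute at most $[e_0]+[e_1]$, and also $[\kappa]\le[e_0]+[e_1]$. So the total class is at most
\[
(s+1)([e_0]+[e_1])+(2N+2s+5^N)[c]\le[1].
\]

Let $G_Q$ be the column of length $N$ with entries $(1-\chi_i)(a_{l(i)}-Q_i)^{-1}(\theta_Q)_i$, interpreted by functional calculus. It has norm $O(1)$. Let $U_Q$ have the first $N$ entries of $\theta_Q$ and the last $s$ entries of $\theta_Q-L(Q)G_Q$. Then $\|U_Q\|=O(1)$ and $\Gamma'U_Q=\theta_Q-L(Q)G_Q$. By \eqref{E:theta},
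\begin{equation}\label{E:pair}
\theta_{Q'}^*\Gamma U_Q=\delta_{Q,Q'}c^2+O(R)\qquad(|Q-Q'|\le2R).
\end{equation}

\emph{Step 4: one bounded column for the whole grid.} For $j\in R\mathbb Z$, let $\varphi_j(t)=\cos(\pi(t-j)/2R)$ if $|t-j|\le R$, and $\varphi_j(t)=0$ otherwise. Thus $\sum_j\varphi_j^2=1$. Put $\tilde a_i=v_ia_{l(i)}v_i^*$. For $Q\in(R\mathbb Z)^I$ put $V_Q=\prod_i\varphi_{Q_i}(\tilde a_i)$, in a fixed order. Then $\sum_QV_Q^*V_Q=1$.

Write $Q'\sim Q$ if $|Q'-Q|\le R$. For a grid point $Q$ with $|Q-\lambda^0|\le w/3$, put $\Theta_Q=\sum_{Q'\sim Q}\theta_{Q'}$. Let $\mathcal S_Q$ be the set of positive functionals on $A$ given by vectors $\eta_1=q\eta_1$ such that $\|\eta_1\|\le2\sum_i\|\xi_i^0\|$ and $\xi=\chi_o\eta_1$ satisfies
\begin{equation}\label{E:S}
\big|\|\xi\|^2-1\big|\le\sqrt\gamma,\qquad\|(1-c)\xi\|^2\le\sqrt\gamma,\qquad\sum_{Q'\not\sim Q}\|V_{Q'}\xi\|^2\le\sqrt\gamma.
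\end{equation}
This set is convex and weak* compact. We claim that there is a column $Y$ over $A$, with $\|Y\|=O(1)$, such that
\begin{equation}\label{E:Y}
\re\langle\Gamma Y\xi,\Theta_Q\xi\rangle\ge1/2\quad\text{on every }\mathcal S_Q.
\end{equation}

Put $T_Q=pV_Q^*V_Qp$. In an irreducible representation, $\sum_Q\|T_Q\|\le\operatorname{Tr}p<\rho$. By the Cauchy--Schwarz inequality, for every $S\subseteq\mathcal Q$ and every vector $\xi$,
\begin{equation}\label{E:CS}
\Big\|\sum_{Q\in S}U_QT_Q\xi\Big\|^2\le\rho\,\max_Q\|U_Q\|^2\sum_{Q\in S}\langle T_Q\xi,\xi\rangle.
\end{equation}
By \ref{F5} this holds in every representation. So $Y_\infty=\sum_{Q\in\mathcal Q}U_QT_Q$ is a column over $A^{**}$ of norm $O(1)$, however fine the grid is.

For $\xi$ as in \eqref{E:S} we have $p\xi=\xi$. By \eqref{E:CS}, the terms with $Q'\not\sim Q$ contribute $O(\gamma^{1/4})$ to $Y_\infty\xi$. By \eqref{E:pair},
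\[
\langle\Gamma Y_\infty\xi,\Theta_Q\xi\rangle=\sum_{Q'\sim Q}\langle T_{Q'}\xi,c^2\xi\rangle+O(\gamma^{1/4}+R)=1+O(\gamma^{1/4}+R).
\]
The functionals of $Y$ appearing in \eqref{E:Y} have a weak* compact convex hull, and every member of it is at least $3/4$ at $Y_\infty$. The claim now follows from Goldstine's theorem and the minimax theorem.

\emph{Step 5: the perturbation.} Define
\begin{gather*}
y_l=\eps\sum_{i\in I_l}\big(\Gamma_iY_ir_i\chi_i+(\Gamma_iY_ir_i\chi_i)^*\big),\\
X_0=0,\qquad X_l=\eps\big(\Gamma_lY_lr(1-\kappa)-(\Gamma_lY_lr(1-\kappa))^*\big)\quad(l\ge1),
\end{gather*}
and $b_l=\exp(X_l)(a_l+y_l)\exp(-X_l)$. We have $y_lF_l=0$ for $l=0,1$, and $X_1$ annihilates both $F_1$ and $h$. So $b\in\mathcal U$ for small $\eps$, and $b$ has a solution satisfying \eqref{E:near}. Put $\xi_i=\exp(-X_{l(i)})\tilde\xi_i$, $\eta_l=\exp(-X_l)\eta$ and $\xi=\chi_o\eta_1$.

The element $a_1+y_1$ commutes with $W$ and agrees with $a_1$ on $1-W$, so $W\eta_1=\eta_1$. Also $h\eta_1=h\eta=\psi(b_0)\eta=0$. Thus $q\eta_1=\eta_1$.

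Since $(a_{l(i)}-\lambda_i)\xi_i=-y_{l(i)}\xi_i=O(\eps)$, we have $\chi_j\xi_i=\delta_{ij}\xi_i+O(\eps)$ whenever $l(i)=l(j)$. Hence $\xi=\tilde\xi_o+O(\eps)$ and $\xi=r_i\xi_i+O(\gamma)$, while $(\tilde a_i-\lambda_i)r_i\xi_i=O(\eps)$. The map $t\mapsto(\varphi_j(t))_j\in\ell^2$ has Lipschitz constant $\pi/2R$. So the isometry $(\varphi_j(\tilde a_i))_j$ sends $\xi$ to within $O(\gamma+\eps/R)=O(\sqrt\gamma)$ of $(\varphi_j(\lambda_i)\xi)_j$. Let $Q$ be a grid point nearest to $\lambda$. Composing the $N$ isometries gives $\sum_{Q'\not\sim Q}\|V_{Q'}\xi\|^2=O(\gamma)$. Therefore $\eta_1$ defines a member of $\mathcal S_Q$.

By \eqref{E:near}, the adjoint terms in $y_{l(i)}\xi_i$ and $X_l\eta$ are $O(\eps\gamma)$, because of the factors $1-c$. Since $\eta_l-\eta_0=-X_l\eta+O(\eps^2)$, the vector $\zeta=(\xi_i)_i$ satisfies
\[
L(\lambda)\zeta=-\eps\Gamma Y\xi+O(\eps\gamma).
\]
By \eqref{E:Y}, $|\langle L(\lambda)\zeta,\Theta_Q\xi\rangle|\ge\eps/2-O(\eps\gamma)$.

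On the other hand, for $Q'\sim Q$ the nonzero entries of $(L(\lambda)-L(Q'))\zeta$ are $(Q_i'-\lambda_i)\xi_i$, and $\xi_i=c\xi_i+O(\gamma)$. So \eqref{E:theta} gives
\[
\Theta_Q^*L(\lambda)\zeta=O(\eps^2+R\gamma)=O(\eps\sqrt\gamma).
\]
For small $\gamma$ the two estimates contradict each other.
\end{proof}

\begin{lem}\label{L:full}
Let $h=h_0+h_1$, where $h_l\in\her(e_l)_+$ are nonzero. For generic $b\in\Omega$, the element $h$ is full in $\C(1,b,h)$.
\end{lem}

\begin{proof}
The set of $b$ for which some finite sum $\sum_ww(b)^*h^2w(b)$ over words $w$ is invertible is open. We show that it is dense. Choose nonzero cutdowns $h_l'=(h_l-\delta)_+$, and a function $f$ with $f(0)=0$ and $f(h)h_l'=h_l'$. Choose $\rho$ with $\rho[h_l']\ge(s+1)[1]$ for $l=0,1$.

By Lemmas \ref{L:open} and \ref{L:transc}, we may start from $a\in\Omega$ such that no nearby tuple has an algebraic vector of degree at most $2\rho$. For $l=0,1$ put
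\[
T_l=h_{1-l}'Z_l(1-\kappa_l),\qquad b_l=a_l+T_l+T_l^*,
\]
with $Z_l$ small and generic. Put $b_l=a_l$ for $l\ge2$. Then $b\in\Omega$.

Suppose no such sum is invertible for $b$. Then the elements $hw(b)$ generate a proper left ideal. So there is a nonzero $\xi$ in an irreducible representation such that $h$ annihilates the span $K$ of the vectors $w(b)\xi$. On $K$, each $b_l$ acts as $(1-f(h))a_l$. Thus $K$ is spanned by the vectors $w\xi$, where $w$ runs over words in these elements, which do not depend on the $Z_l$. For $l=0,1$ we have
\[
0=h_{1-l}'b_lw\xi=\big(h_{1-l}'a_lw+(h_{1-l}')^2Z_l(1-\kappa_l)w\big)\xi.
\]
Apply Lemma \ref{L:trans}(a), with $N=1$, to the countably many $\rho$-tuples of words. It gives $\dim(1-\kappa_l)K<\rho$. Since $(1-\kappa_0)+(1-\kappa_1)\ge1$, we get $\dim K<2\rho$. So $\xi$ is algebraic for $b$ of degree at most $2\rho$, a contradiction.
\end{proof}

We can now say what a small perturbation is able to store.

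\begin{lem}\label{L:store}
There is a regular $e$ such that, for generic $a\in\Omega$, there are nonzero $h_1,h_2,\ldots\in A_+$ and finite families $(w_j)_j$ in $A$ and $(u_{n,k})_k$ in $h_nA$ with the following properties.
\begin{enumerate}
\item $\sum_jw_j^*ew_j=1$, and $\sum_ku_{n,k}^*u_{n,k}=1$ for each $n$.
\item Suppose we are given nine positive elements of $\her(e)$ and, for each $n$ in a finite set $S$, at most $n$ elements of $h_nA$. Then there are tuples $b$ arbitrarily close to $a$ such that $\C(1,b)$ contains all these elements, as well as $a$, $e$, the $w_j$, and the $u_{n,k}$ with $n\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose infinitely many open intervals in $(15/16,1)$, with disjoint closures, which meet the spectrum of $e_1$. They define nonzero orthogonal hereditary subalgebras $J_1,J_2,\dots$ of $\her(e_1)$. In the same way choose two hereditary subalgebras $H_1,H_2$ of $\her(e_0)$. Call the spaces $\overline{J_iAH_j}$ \emph{blocks}.

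We first show that finitely many elements lying in distinct blocks can be stored. Let $Y=v|Y|$ be a small positive multiple of their sum, and put $X=Y-Y^*$. Let $b_1=\exp(X)a_1\exp(-X)$, and let $b_l=a_l$ for $l\ne1$. Take $f$ equal to $0$ below $7/8$ and to $1$ above $15/16$. Since $f(a_l)=f(e_l)$ for $l=0,1$, a computation with $2\times2$ matrices gives
\[
(1-f(b_0))f(b_1)f(b_0)=-\tfrac12v\sin(2|Y|).
\]
So $\C(1,b)$ contains $Y$, and hence $a_1$. By Lemma \ref{L:Omega}, functions of $a_0$ and $a_1$ then separate the blocks of $Y$.

By \ref{F1} and Lemma \ref{L:diffuse}, choose a regular $e\in H_1$ and elements $t_1,\dots,t_{10}$ with $t_i^*t_i=e$ and $t_it_i^*\in J_i$. For each $m$, choose a nonzero $\bar h_m\in(H_2)_+$ and $t_{m,1},\dots,t_{m,m}$ with $t_{m,i}^*t_{m,i}=\bar h_m$. We arrange that each $t_{m,i}t_{m,i}^*$ lies in its own $J_k$, with $k>10$. By Lemma \ref{L:full}, for generic $a$ the element $e$ is full in $\C(1,a,t_{10})$, and each $\bar h_m$ is full in $\C(1,a,t_{m,1})$. Choose $w_1,\dots,w_L$ in the first of these algebras with $\sum_jw_j^*ew_j=1$. Put $h_n=\bar h_{nL}$, and choose the $u_{n,k}$ in $h_n\C(1,a,t_{nL,1})$ so that (1) holds.

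For (2), store $t_{10}$ and all $t_{nL,i}$ with $n\in S$. For the $i$th positive element $y$, store $v_iy^{1/2}$, where $v_i$ is the polar part of $t_i$. For each given $h_nr$ and each $j\le L$, store $t_{nL,i}\,rw_j^*e$, using a different $i$ for each pair $(r,j)$. All these elements lie in distinct blocks. From them we recover $y$ and $h_nr=\sum_j(h_nrw_j^*e)w_j$.
\end{proof}

\subsection{Main Results}\label{S:results}

\begin{thm}\label{T:main}
Let $A$ be a simple separable unital C*-algebra whose $2$-quasitraces are traces, for example an exact one. If $\sr(A)\le s<\infty$, then the tuples which generate $A$ form a dense $G_\delta$ subset of $A_\sa^{s+1}$.
\end{thm}

\begin{proof}
The result is well known for matrix algebras, so let $A$ be infinite-dimensional. As $\C(b)$ is an ideal of $\C(1,b)$ and $A$ is simple, we may adjoin the unit. For $x\in A$ and $\delta>0$, the set of tuples $b$ with $\operatorname{dist}(x,\C(1,b))<\delta$ is open. By Baire's theorem it suffices to show that this set is dense. Affine changes of the coordinates do not change $\C(1,b)$. So, by Lemma \ref{L:marked}, it is enough to find such $b$ arbitrarily close to a generic point $a$ of an associated space $\Omega$. We take $a$ to be transcendental and to satisfy Lemma \ref{L:store}, and we put $E=\her(e)$.

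We have $x=\sum_{i,j}w_i^*(ew_ixw_j^*e)w_j$. Thus it suffices to approximate finitely many elements $x_1,\dots,x_K\in E_\sa$ to within a given $2\eps$. Put $h=h_{K+1}$, and choose $\eta>0$ with $4K\eta^2/\eps^2<\inf_\tau d_\tau(h)$. Take $y_1,\dots,y_4$ and $x_k'$ from Lemma \ref{L:tracial}, and put $m=\sum_k(x_k-x_k')^2$. Let $g,g'$ be functions of $m$ with values in $[0,1]$, where $g$ rises from $0$ to $1$ on $[\eps^2/2,\eps^2]$ and $g'$ does so on $[\eps^2/4,\eps^2/2]$. Put $z_k=g(x_k-x_k')g$. Then
\[
\|x_k-x_k'-z_k\|\le2\eps,\qquad g'g=g,\qquad\sup_\tau d_\tau(g')<\inf_\tau d_\tau(h).
\]
Let $P$ be the support projection of $g$. By Lemma \ref{L:thin}, there are $Z\in A$ and $\rho$ such that $q=P\wedge\ker hZ$ has rank less than $\rho$ in every irreducible representation.

Choose $n>K+1$ with $n\ge(s+1)\rho K$, and form the maps $R_{l,d}$ of \eqref{E:R} from the family $(u_{n,k})_k$. They send $A$ into $h_nA$. By Lemma \ref{L:store}, there is $b$ as close to $a$ as we wish such that $B=\C(1,b)$ contains $a$, $e$, the $w_j$, the $u_{n,k}$, and
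\[
(y_i)_\pm,\ g\in E_+,\qquad hZ,\ hZz_k\in hA,\qquad R_{l,d}(z_k)\in h_nA.
\]
In particular $x_k'\in B$. It remains to prove that each $z=z_k$ belongs to $B$. By the Hahn--Banach theorem, it is enough to show that $z\in B''$ in every separable representation of $A$.

The projections $P$ and $q$ belong to $B''$, and $P-q$ is the right support of $hZP$. Since $hZPz=hZz\in B$, we have $(P-q)z\in B''$. As $z=PzP$ is self-adjoint, it follows that $z-qzq\in B''$. The coefficients of $R_{l,d}$ lie in $B$, so $R_{l,d}(qzq)\in B''$ as well.

Let $Q$ be the central support of $q$ in $B''$. As in \ref{F5}, the algebra $qB''q\subseteq qA''q$ satisfies a polynomial identity. Hence $B''Q$ is of type I, and in particular injective. Let $\mathbb E$ be a conditional expectation onto $B''Q$ from the algebra of all operators on the range of $Q$. Put
\[
\Delta=qzq-\mathbb E(qzq)\in qA''q.
\]
Because $\mathbb E$ is a bimodule map, $R_{l,d}(\Delta)=0$ for all $l$ and $d$. Disintegrate the representation into irreducible ones. In almost every fibre, $\Delta$ has rank less than $\rho$ and satisfies the same equations. By Lemma \ref{L:recover}, $\Delta=0$. So $qzq\in B''$, and therefore $z\in B''$.
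\end{proof}

The number $s+1$ is plainly optimal for $s=1$. For larger $s$ we use Villadsen's second construction \cite{V}. The idea of obstructing generation by a Chern class which forces a common eigenvector comes from \cite{ELN1}.

\begin{thm}\label{T:sharp}
For every $s\ge2$ there is a simple unital AH algebra of stable rank $s$ whose minimal number of self-adjoint generators is $s+1$.
\end{thm}

\begin{proof}
Start with a point $X_0$ and the trivial line bundle $E_0$. Given $(X_{j-1},E_{j-1})$, choose a list $S_j$ of at least two points of $X_{j-1}$, with repetitions allowed. Put $\sigma_j=|S_j|\operatorname{rank}E_{j-1}$ and
\[
X_j=X_{j-1}\times\mathbb{CP}^{(s-1)\sigma_j},\qquad E_j=E_{j-1}\oplus\Big(\bigoplus_{x\in S_j}(E_{j-1})_x\Big)\otimes\gamma_j,
\]
where $\gamma_j$ is the tautological line bundle of the new factor. Let $A_j$ be the algebra of sections of $\operatorname{End}E_j$. Embed $A_{j-1}$ in $A_j$ by $f\mapsto f\oplus(\bigoplus_xf(x))\otimes1$. Choose the lists so that their images together are dense in each $X_i$. Then the limit $A$ is simple. If $E_j$ has rank $k$, then $\dim X_j=2(s-1)(k-1)$. Nistor's formula \cite{N} gives $\sr(A_j)=\lceil(s-1)(k-1)/k\rceil+1\le s$, so $\sr(A)\le s$.

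Let $\ell$ be the tautological line bundle on the projective bundle of $E_j$, and put $t=c_1(\ell^*)$. The cohomology ring of this space is $H^*(X_j)[t]/(P)$, where
\[
P=tQ,\qquad Q=\prod_{1\le i\le j}(t+c_1(\gamma_i))^{\sigma_i}.
\]
An element of $A_j$ gives a section of $\operatorname{Hom}(\ell,E_j/\ell)$ which vanishes exactly at its eigenlines. This bundle has Euler class $P'=Q+tQ'$. Since $s,\sigma_i\ge2$, the polynomial $Q$ divides $(Q')^s$. So, modulo $P$,
\[
(P')^s\equiv Q^s\equiv Q(0)^{s-1}Q\not\equiv0.
\]
Hence any $s$ self-adjoint elements $a_l$ of $A_j$ have a common eigenvector. This gives a state $\phi$ of $A$ with $\phi(a_l^2)=\phi(a_l)^2$ for all $l$. By weak* compactness, such a state exists for any $s$ self-adjoint elements of $A$. The unital algebra they generate then has a character, so it is not $A$.

Theorem \ref{T:main} now shows both that $\sr(A)=s$ and that $s+1$ self-adjoint elements suffice.
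\end{proof}

\begin{cor}
A simple separable unital exact C*-algebra of stable rank one is singly generated, and a generic element is a generator.
\end{cor}

Simple unital AH algebras with diagonal maps have stable rank one \cite{EHT}. So this recovers their single generation \cite{LNR} and shows that their generators are dense.

For separable unital $A$, the inequality $\gr(A)\le s$ means that generating tuples are dense in $A_\sa^{s+1}$, and $\rr(A)\le\gr(A)$ always holds \cite{Th}.

\begin{cor}
A simple separable unital exact C*-algebra satisfies $\rr(A)\le\gr(A)\le\sr(A)$. If it is not finitely generated, its stable rank is infinite.
\end{cor}

Finally, the algebra of stable rank $s$ constructed in \cite{V} has real rank at least $s-1$, and the algebras of \cite{ELN1} have stable rank at most four.

\begin{cor}
Villadsen's algebra of the second type with stable rank $s<\infty$ has generator rank $s-1$ or $s$. Each of the algebras of \cite{ELN1}, although not singly generated, is generated by five self-adjoint elements.
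\end{cor}

\end{document}
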